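\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\dd}{{\mathsf d}}

\title[Failure of scattering for NLS on $\R^d\times\T$]
{Failure of scattering in the energy space for NLS on $\R^d\times\T$ below the power $4/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq4$ and every power $\alpha<4/d$, the defocusing NLS on $\R^d\times\T$ has arbitrarily small $H^1$ solutions which do not scatter in $H^1$. Hence the threshold $4/d$ in the scattering theorem of Tzvetkov and Visciglia is optimal in these dimensions.
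\end{abstract}

\maketitle

\section{Introduction}
Tzvetkov and Visciglia \cite{TV} studied, up to a reversal of time, the Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta_{x,y}u=|u|^\alpha u,\quad (t,x,y)\in\R\times\R^d\times\T,\\
u(0)=f\in H^1_{x,y}.
\end{cases}
\end{equation}
For $0<\alpha<4/(d-1)$ they obtained a unique solution $u\in\mathcal C(\R;H^1_{x,y})$, with conserved mass and energy. Their main theorem says that all these solutions scatter in $H^1_{x,y}$ if $4/d<\alpha<4/(d-1)$. For $\alpha\leq2/d$ scattering fails, even in $L^2$, for every nonzero datum $f(x)\in C_0^\infty(\R^d)$ (see \cite{Ba}, \cite{Caz}). This leaves the short range powers $2/d<\alpha<4/d$. They are excluded in \cite{TV} on the ground that $H^1$ scattering is not known for them on $\R^d$. Our goal is to show that on $\R^d\times\T$ it is false.

\begin{thm}\label{main}
Let $d\geq4$ and $2/d<\alpha<4/d$, or $d=3$ and $2/3<\alpha\leq1$. For every $E>0$ and $0<\varepsilon<E/2$ there exist $f,f_+\in H^1_{x,y}$, with
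$$\|f\|_{H^1_{x,y}}\leq E+\varepsilon,\qquad \|f_+\|_{H^1_{x,y}}\leq\varepsilon,$$
such that the solution to \eqref{NLS} satisfies:
\begin{enumerate}
\item $\lim_{t\to+\infty}\|u(t)-e^{it\Delta_{x,y}}f_+\|_{H^s_{x,y}}=0$ for every $s<1$;
\item $\|u(t)\|_{H^1_{x,y}}\geq E-\varepsilon$ for every $t\geq0$.
\end{enumerate}
In particular $e^{-it\Delta_{x,y}}u(t)$ has no limit in $H^1_{x,y}$ as $t\to+\infty$.
\end{thm}

Thus almost all the energy of $u$ escapes to infinite frequency. Together with the results recalled above, this gives the following classification.

\begin{cor}
Let $d\geq4$, $0<\alpha<4/(d-1)$ and $\alpha\neq4/d$. The following are equivalent:
\begin{enumerate}
\item every solution to \eqref{NLS} scatters in $H^1_{x,y}$;
\item every solution which is small enough in $H^1_{x,y}$ scatters in $H^1_{x,y}$;
\item $\alpha>4/d$.
\end{enumerate}
\end{cor}

\begin{remark}
The later scattering results on waveguides concern $\alpha\geq4/d$. We mention \cite{CGYZ}, \cite{CGZ} for $\alpha=4/d$ in dimensions $d=2,1$, \cite{Zh} for $\alpha=4/(d-1)$ and $d=2,3$, and \cite{Luo} for small data at the critical regularity. On $\R^d$, with $2/d<\alpha<4/d$, the $H^1$ solutions of finite variance scatter in $L^2$ by \cite{TY} and in $H^1$ by \cite{BGTV}; see \cite{SW} for weaker weights. Solutions unbounded in $H^s$, $s>1$, are known for the long range cubic equation on $\R\times\T^k$, $2\leq k\leq4$, when $s$ is large \cite{HPTV}, and on $\T^2$ \cite{Ch}. In Theorem~\ref{main} the nonlinearity is short range, and compactness is lost in the energy norm itself.
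\end{remark}

\begin{remark}
Our solutions are also solutions on $\R^d\times\T^k$. Hence for $d\geq3$ and $k\geq3$, small data scattering in $H^1(\R^d\times\T^k)$ fails for every $0<\alpha\leq4/(d+k-2)$, that is for all energy subcritical and critical powers.
\end{remark}

\begin{remark}
We expect Theorem~\ref{main} to hold for $2/d<\alpha<4/d$ in every dimension. We do not prove it for $d=1,2$, nor for $d=3$ and $1<\alpha<4/3$. The main obstacle is Lemma~\ref{mono}, which requires $\alpha\leq1$. The power $\alpha=4/d$ is not considered here.
\end{remark}

From now on $d,\alpha,E$ are as in Theorem~\ref{main}, so that $d\geq3$ and $\alpha\leq1$, and $F(z)=|z|^\alpha z$. The positive constants $c,C$ depend only on $d,\alpha,E$. The integer $n_0$ is large, and $o(1)$ refers to $n_0\to\infty$, uniformly in $n\geq n_0$. Theorem~\ref{main} will follow from the next proposition.

\begin{prop}\label{key}
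There exist times $t_{n_0}<t_{n_0+1}<\dots$ tending to infinity and a function $v$ on $[t_{n_0},\infty)$, continuous in $L^2$ and locally bounded in $H^1$, such that for $n\geq n_0$
\begin{gather}
\label{action}\int_{t_{n_0}}^{t_{n+1}}\|v\|_{L^\infty}^\alpha dt\leq Cn^{11/6},\\
\label{error}\int_{t_n}^{t_{n+1}}\|i\partial_tv+\Delta v-F(v)\|_{L^2}dt\leq\exp(-cn^{19/10}),\\
\label{norms}\|v(t_n)\|_{L^2}=o(1),\quad\|v(t_n)\|_{H^1}=E+o(1),\quad\|\Pi\partial_yv(t_{n_0})\|_{L^2}=E+o(1),
\end{gather}
where $\Pi$ projects on the $y$-frequencies $|N|\leq2^{n_0}$. Moreover $e^{-it\Delta}v(t)$ converges in $L^2$ to a function of $H^1$ norm $o(1)$.
\end{prop}

The function $v$ is a sum of modulated waves. At time $t_n$ the energy is carried by a few of them, the \emph{signal}, with $y$-frequencies of size $|\lambda|^n$ and mass of size $|\lambda|^{-2n}$, where $|\lambda|>1$. During $[t_n,t_{n+1}]$, which we call step $n$, the signal is crossed by fast waves of small energy, the \emph{pumps}. Each crossing switches on one exact resonance, and we call it a \emph{gate}. A first gate moves the energy to higher $y$-frequencies. The signal then spreads in $x$ by a factor $e^{cn}$. Further gates correct its profile and almost stop its expansion, so that after a long wait the nonlinearity can act again. Step $n$ contributes $Cn^{5/6}$ to \eqref{action}, while the semiclassical parameter is divided by $e^{cn}$ because $\alpha<4/d$. This is why \eqref{error} beats the exponential of \eqref{action}.

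\begin{remark}
We rely on multiphase weakly nonlinear geometric optics, for which we refer to \cite{JMR}, \cite{CDS}. The idea of moving energy along a specially designed resonant set comes from \cite{CKSTT}. Solving backwards from a sequence of final times is a classical device, see \cite{Me}.
\end{remark}

\section{Some properties of the nonlinearity}
All tori carry the normalized Haar measure. The first lemma is a variant of an inequality used in \cite{CH} for the logarithmic equation.

\begin{lem}\label{mono}
For $u,v\in\C$ we have $|\mathrm{Im}\,(F(u)-F(v))(\bar u-\bar v)|\leq|v|^\alpha|u-v|^2$.
\end{lem}
\begin{proof}
The left hand side equals $\big||u|^\alpha-|v|^\alpha\big|\,|\mathrm{Im}(u\bar v)|$. We use $|\mathrm{Im}(u\bar v)|\leq|v||u-v|$ and $|r^\alpha-1|\leq|r-1|$ for $r\geq0$.
\end{proof}

Let $a=(a_j)$ be a finite family of complex numbers, $|a|=\sum|a_j|$ and $U=\sum a_je^{i\omega_j}$. Let $\rho=(\rho_j)$ be an integer vector with $\sum\rho_j=0$, which is zero or has an entry $\pm1$. We set
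$$\Gamma_\rho=\{\omega:\ \rho\cdot\omega=0\ \mathrm{mod}\ 2\pi\},\qquad F_j^\rho(a)=\int_{\Gamma_\rho}F(U)e^{-i\omega_j}d\omega.$$
This average selects the Fourier coefficients of $\omega\mapsto F(U)$ at the frequencies $e_j+\Z\rho$.

\begin{lem}\label{avg}
The following properties hold:
\begin{enumerate}
\item $F_j^\rho$ is $C^1$ and positively homogeneous of degree $1+\alpha$, its differential is $\alpha$-H\"older, and $F_j^\rho((e^{i\omega_k}a_k)_k)=e^{i\omega_j}F_j^\rho(a)$ for $\omega\in\Gamma_\rho$.
\item The vector $(\mathrm{Im}\,\bar a_jF_j^\rho(a))_j$ is a multiple of $\rho$.
\item $F_j^0(a)=G_ja_j$, where $G_j$ is a real $\alpha$-H\"older function of the moduli $|a_k|$, vanishing at $0$. If $a_k=0$ for some $k\neq j$ with $|\rho_k|=1$, then $F_j^\rho(a)=F_j^0(a)$.
\item $F_j^\rho(a)=0$ if $a_j=0$ and $\rho_j$ is even. The same holds if $a$ vanishes on a set $S\ni j$ with $\sum_{k\in S}\rho_k=0$.
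\end{enumerate}
\end{lem}
\begin{proof}
Property (1) is inherited from $F$, and its last part gives (4). We have $F_j^\rho=\partial_{\bar a_j}\frac2{\alpha+2}\int_{\Gamma_\rho}|U|^{\alpha+2}$. This integral is invariant under the action of $\Gamma_\rho$, whence (2). For (3) we put $U'=U-a_je^{i\omega_j}$ and
$$G_j=\int_0^1\!\!\int(\partial_zF+e^{-2i\omega_j}\partial_{\bar z}F)(U'+\sigma|a_j|e^{i\omega_j})\,d\omega\,d\sigma,$$
which is real by (2). If $|\rho_k|=1$, the angles other than $\omega_k$ are independent and uniformly distributed on $\Gamma_\rho$.
\end{proof}

\section{Fixing the frequencies and the scales}
Let $\lambda=-1.324\ldots$ be the real root of $x^3-x+1$. Then $\lambda^2$ is the only real root of $x^3-2x^2+x-1$. By P\'olya's theorem \cite[Theorem 56]{HLP}, a polynomial which is positive on $[0,\infty)$ has positive coefficients after multiplication by a large power of $1+x$. Hence we can fix $k$ such that
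$$\sum_{j=0}^Kr_jx^j:=(1+x)^k(x^3-x+1)(x^3-2x^2+x-1)=(x-\lambda^2)\sum_{j=0}^{K-1}\mu_jx^j$$
with $\mu_0,\dots,\mu_{K-1}>0$. With $\mu_{-1}=\mu_K=0$ we have
\begin{equation}\label{shift}
r_0=-1,\qquad r_K=1,\qquad\mu_j+\lambda^{-2}r_j=\lambda^{-2}\mu_{j-1}\quad(0\leq j\leq K).
\end{equation}
We also put $r_{K+1}=-(r_0+\dots+r_K)>0$ and $\mu_{K+1}=1$.

Every gate will have $8d$ pumps, indexed by $(l,k,\pm)$ with $1\leq l\leq d$, $1\leq k\leq4$. The entry of $\rho$ at such a pump, its \emph{weight}, is $\mathsf w_k$, where
$$(\mathsf w_1,\mathsf w_2,\mathsf w_3,\mathsf w_4)=(-2,1,2,-1).$$
We write $\mathsf w\in\Z^{8d}$ for the vector of weights, and $a=(b,p)$ with $p\in\C^{8d}$ the pump amplitudes.

\begin{lem}\label{control}
Let $\rho=(r_0,\dots,r_{K+1},\mathsf w)$. There is $\tau_0>0$ with the following property. If $|b_j(0)|^2=\mu_j$ for $0\leq j\leq K+1$, there is $p\in C_0^\infty((0,\tau_0);\C^{8d})$ such that the solution to $i\dot b_j=F_j^\rho(b,p(\tau))$ satisfies
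$$|b_j(\tau_0)|^2=\lambda^{-2}\mu_{j-1},\qquad0\leq j\leq K.$$
The function $p$ depends on $b(0)$ only through a constant phase in one component.
\end{lem}
\begin{proof}
We give one pump a large value $M$, another one, of weight $1$, the value $\zeta(\tau)e^{i\vartheta(\tau)}$ with $0\leq\zeta\leq1$, and the remaining ones the value $1$. While $\zeta=0$ the $|b_j|$ are constant by Lemma~\ref{avg}(3), so the other pumps can be switched on before $\zeta$ and off after it.

We look for $b_j=\beta_je^{i\vartheta_j}$ with $\beta_j$ real and $\vartheta=\pm\frac\pi2-\sum r_j\vartheta_j$. Then
$$e^{-i\vartheta_j}F_j^\rho=\sum_{m\in\Z}(\pm i)^m\hat F(e_j+m\rho),$$
where $\hat F(\nu)$ are the Fourier coefficients of $F(U)$ for the real amplitudes. Write $U=Me^{i\omega_1}(1+z)$ and expand $(1+z)^{1+\alpha/2}(1+\bar z)^{\alpha/2}$. We see that $\hat F(\nu)$ is a real power series in the amplitudes other than $M$, divisible by their product with exponents $|\nu_k|$. This monomial is the term of lowest order in $1/M$, and its coefficient is not zero because $\alpha/2\notin\Z$.

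Hence the even $m$ contribute $\beta_jP_j$ and the odd $m$ contribute $iO_j$, with $P_j,O_j$ real analytic in $(\beta,\zeta)$. It is enough to solve $\dot\beta_j=O_j$, $\dot\vartheta_j=-P_j$. In $O_K$ the leading term comes from $m=-1$. Thus
$$O_K=\zeta\beta_0\Theta,\qquad\Theta=\Theta_0\prod_{j\neq0,K}\beta_j^{|r_j|},$$
where $\Theta_0>0$ on a given bounded set if $M$ is large and the sign is suitably chosen. By Lemma~\ref{avg}(2), $O_0=-\zeta\beta_K\Theta$ and $\beta_j^2=\mu_j+r_j\beta_K^2$. Since $\beta_K^2\leq\mu_0=\lambda^{-2}$, \eqref{shift} shows that the $\beta_j$ with $j\neq0,K$ stay bounded away from zero. So $(\beta_0,\beta_K)$ rotates with angular speed comparable to $\zeta$. By continuity a bump function $\zeta$ gives the total angle $\pi/2$, and we conclude by \eqref{shift}. The last assertion follows from Lemma~\ref{avg}(1).
\end{proof}

\begin{lem}\label{linear}
Let $\rho=(e_j-e_{j'},\mathsf w)$. There are $p^0\in\R^{8d}$ and real constants $\mathsf c_0$ and $\mathsf c_1\neq0$ such that, for $\zeta\geq0$,
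$$F_j^\rho(b,\zeta p^0)=\zeta^\alpha(\mathsf c_0b_j+\mathsf c_1b_{j'})+O(|b|^{1+\alpha}).$$
The same holds with $j,j'$ exchanged. For the other components of $b$ it holds without the term containing $\mathsf c_1$.
\end{lem}
\begin{proof}
We expand $F(U)$ to first order around the pump part $P$ of $U$. A common rotation of the angles of $b$ preserves $\Gamma_\rho$, so only the term $(1+\frac\alpha2)|P|^\alpha(U-P)$ contributes. Thus $\mathsf c_1$ is $1+\frac\alpha2$ times the Fourier coefficient of $|\sum p_k^0e^{i\omega_k}|^\alpha$ at $\mathsf w$. As in the previous proof, it is not zero for $p^0=(M,1,\dots,1)$ and $M$ large.
\end{proof}

Next we fix the scales. Let $k_*=3K(d^2+2)$, let $\delta_*\leq1/(10k_*)$ be a power of $2$, and set
$$m_n=\frac{E^2\lambda^{-2n}}{\sum_{j<K}\mu_j\lambda^{2j}},\quad R_n=2^{\lfloor n/(3d+3)\rfloor},\quad L_n=R_1\cdots R_{n-1},\quad\eta_n=2^{-\lfloor n^{3/2}\rfloor}.$$
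Let $T_n$ and $\delta_n$ be the powers of $2$ such that
\begin{equation}\label{Tn}
5\tau_0/\delta_*\leq T_n(m_nL_n^{-d})^{\alpha/2}<10\tau_0/\delta_*,\qquad\tfrac12n^{-5/2}<\delta_n\leq n^{-5/2},
\end{equation}
and put $s_n=T_{n+1/2}=R_nT_n$ and $t_n=8s_{n-1}$. We have $T_{n+1}/T_n\sim R_n^{d\alpha/2}$ with $1<d\alpha/2<2$. Hence
\begin{equation}\label{scales}
\frac{s_n}{T_{n+1}}=\frac{L_{n+1}/T_{n+1}}{L_n/T_n}\leq e^{-cn},\qquad\frac{L_n}{T_n}\leq e^{-cn^2},\qquad h_n:=\frac{T_n}{L_n^2}\leq e^{-cn^2}.
\end{equation}
In the \emph{units of step $n$} we measure $t,x,u$ in multiples of $T_n,L_n,T_n^{-1/\alpha}$. The equation becomes $i\partial_tu+h_n\Delta_xu+T_n\partial_y^2u=F(u)$. The quantity $\int\|u\|_{L^\infty}^\alpha dt$ is unchanged and $L^2$ norms are increased. In these units we write
$$H_0=\exp(n^{19/10}),\qquad H=\exp(n^{39/20}).$$
Every fixed power of $H_0$ is $H^{o(1)}$, and every fixed power of $H$ is $h_n^{-o(1)}$.

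\section{Fixing the phases and their resonances}
A \emph{wave} $j$ consists of an integer $N_j$ and a map $X_j(\xi)=(X_{j,1}(\xi_1),\dots,X_{j,d}(\xi_d))=\nabla S_j(\xi)$. Its rays are $x=X_j(\xi)+t\xi$, $t\geq0$. Solving for $\xi$ defines the velocity $\xi_j(t,x)$, whose components satisfy Burgers' equation. We set $J_j(t,\xi)=\prod_l|t+X'_{j,l}(\xi_l)|$ and
$$\Phi_j=\tfrac12\big(x\cdot\xi_j-\tfrac t2|\xi_j|^2-S_j(\xi_j)\big)-\tfrac\pi4\sum_l\mathrm{sgn}(t+X'_{j,l})+N_jy-N_j^2t.$$
Thus $\nabla_x\Phi_j=\xi_j/2$ and $\partial_t\Phi_j=-|\xi_j|^2/4-N_j^2$.

In each direction the graph $x=X(\xi)$ will be one of two kinds of curves. The \emph{line} $x=z+T\xi$ has velocity $\ell_{T,z}=(x-z)/(t+T)$. The \emph{hyperbola}
$$(x-z-T\xi)(x-T^*\xi)=\kappa,\qquad T,T^*,\kappa>0,\quad T\neq T^*,$$
has two branches. Both are graphs over $\R$ with $X'$ between $T$ and $T^*$. With $\ell=\ell_{T,z}$ and $\ell^*=\ell_{T^*,0}$, their velocities satisfy
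\begin{gather}
\label{branch}\xi_\pm=\frac{\ell+\ell^*}2\pm w,\qquad w=\Big(\frac{(\ell-\ell^*)^2}4+\frac\kappa{(t+T)(t+T^*)}\Big)^{1/2},\\
\label{trace}\xi_++\xi_-=\ell+\ell^*,\qquad\xi_+^2+\xi_-^2=\ell^2+(\ell^*)^2+\frac{2\kappa}{(t+T)(t+T^*)}.
\end{gather}

\noindent{\em The signal waves of step $n\geq n_0$.} They form the class $n$, made of waves $(n,j)$ with $0\leq j\leq K+1$, and the class $n+\frac12$, made of waves $(n+\frac12,j)$ with $1\leq j\leq2K$. The wave $(\sigma,j)$ uses in every direction the line with $T=T_\sigma$ and $z=\eta_nL_n\sqrt{\mathsf p_j}$, where $\mathsf p_0,\mathsf p_1,\dots$ are the prime numbers. The $y$-frequencies are
$$N_{(n,j)}=N_{(n+\frac12,j)}=N_{(n+\frac12,K+j)}=\lfloor\lambda^{n+j}\rfloor\quad(1\leq j\leq K),$$
together with $N_{(n,0)}=\lfloor\lambda^n\rfloor$ and $N_{(n,K+1)}=0$. We call $(n,K+1)$ the \emph{sink}, since it will receive the mass lost by the others. The waves $(n+\frac12,K+j)$, $1\le j\le K$, are the \emph{seeds}; they will correct the profile of the signal.

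\medskip
\noindent{\em The gates of step $n$.} A gate $g$ has parameters $(s,L,\delta)$ and an integer vector $\rho^g$. This vector equals $\mathsf w$ on the $8d$ pumps of $g$, vanishes on all other pumps, and has the following signal part.
\begin{itemize}
\item The \emph{conversion gate} has $(s,L,\delta)=(T_n,L_n,\delta_*)$ and signal part $\sum_{j=0}^{K+1}r_je_{(n,j)}$.
\item The $3K$ \emph{linear gates} have $(s,L,\delta)=(s_n,L_{n+1},\delta_n)$. For $j=1,\dots,K$ in turn, their signal parts are
$$e_{(n,j)}-e_{(n+\frac12,j)},\quad e_{(n+\frac12,j)}-e_{(n+\frac12,K+j)},\quad e_{(n+\frac12,j)}-e_{(n+1,j-1)}.$$
\end{itemize}
Each gate has a time window $I_g$ of length $\delta s$ and focal times $t_{g,l,l'}$, $l\neq l'$. We take the endpoints and the focal times to be distinct points $s(1+k\delta)$, $0\leq k\leq k_*$. The windows are disjoint, come in the order above, and contain no focal time. We also choose distinct numbers $T_g^*\in\{2s,\dots,(3K+1)s\}$. By \eqref{scales} they differ from all the $T_\sigma$.

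For every gate there are two lines such that, in each direction $l$,
\begin{equation}\label{twolines}
\sum_{j\ \rm signal}\rho_j^g\xi_{j,l}=\ell'-\ell'',\qquad\sum_{j\ \rm signal}\rho_j^g\xi_{j,l}^2=(\ell')^2-(\ell'')^2.
\end{equation}
This is clear for a linear gate. For the conversion gate we take $\ell_{T_n,z'}$, $\ell_{T_n,z''}$ with $z'-z''=\sum r_jz_j\neq0$ and $(z')^2-(z'')^2=\sum r_jz_j^2$.

Fix positive algebraic numbers $\gamma_{lk}$, $1\leq l\leq d$, $1\leq k\leq4$, whose linear relations over $\Q$ are generated by
\begin{equation}\label{gamma}
\sum_l(2\gamma_{l1}-\gamma_{l2})=0,\qquad\sum_l(2\gamma_{l3}-\gamma_{l4})=0.
\end{equation}
In the direction $l$, the pump $(l,k,\pm)$ of $g$ uses the branch $\xi_\pm$ of the hyperbola with
$$\ell=\ell'\ \ (k=1,2),\qquad\ell=\ell''\ \ (k=3,4),\qquad T^*=T_g^*,\qquad\kappa=\gamma_{lk}R_n^2L^2(1+T/s).$$
In a direction $l'\neq l$ it uses the line with velocity $x_{l'}/(t-t_{g,l,l'})$. The eight pumps with the same $g$ and $l$ form a \emph{beam}. The weights in a beam add up to zero, so \eqref{trace}, \eqref{twolines} and \eqref{gamma} give
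\begin{equation}\label{relation}
\sum_j\rho_j^g=0,\qquad\sum_j\rho_j^g\xi_j=0,\qquad\sum_j\rho_j^g|\xi_j|^2=0.
\end{equation}

We choose the $y$-frequencies of the pumps so that $\sum\rho_j^gN_j=\sum\rho_j^gN_j^2=0$. For a linear gate they are zero. For the conversion gate the pumps must contribute to these two sums integers $P_1=O(1)$ and $P_2=O(|\lambda|^n)$ of the same parity, because $\lambda$ and $\lambda^2$ are roots of $\sum_{j\leq K}r_jx^j$. Let $M=\lfloor|\lambda|^{n/2}\rfloor$ and $(u_1,u_2,u_3)=(M,1,P_1-M-1)$. Write $P_2-\sum u_k^2=2(Mv_1+v_2)$ with $0\leq v_2<M$, and let $v_3=0$. We assign $u_k+v_k$ to three pumps of weight $1$, $v_k$ to three pumps of weight $-1$, and $0$ to the others. Thus
\begin{equation}\label{pumpN}
N_j^2\leq C|\lambda|^n\quad\hbox{for every pump of step }n.
\end{equation}
Now $\rho^g\cdot\Phi$ is constant for $t\in I_g$. By adding a constant to one $S_j$ we arrange that it is zero.

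For a finitely supported integer vector $\nu$ with $\sum\nu_j=1$, set
$$D_\nu=\Big|\sum\nu_j\xi_j\Big|^2-\sum\nu_j|\xi_j|^2.$$
The next lemma says that there are no resonances besides those we have built.

\begin{lem}\label{closed}
If $D_\nu\equiv0$, then $\nu=e_j+\sum_gk_g\rho^g$ for some wave $j$ and integers $k_g$.
\end{lem}
\begin{proof}
Each component $\xi^{(l)}(t,x_l)$ of $\sum\nu_j\xi_j$ solves $\xi_t+\xi\xi_x=0$. By \eqref{branch}, $\xi^{(l)}=m+\sum_kd_kw_k$. Here $m$ is rational, and affine in $x$, $k$ runs over the hyperbolas in the direction $l$, and $d_k$ is the difference of the entries of $\nu$ at the two branches. Up to a square, $w_k^2$ is the irreducible polynomial
$$\big((T^*-T)x-z(t+T^*)\big)^2+4\kappa(t+T)(t+T^*).$$
No two of these are proportional, since the discriminant in $x$ would then force the same $T$, $T^*$ and $\kappa$. Hence $1$, the $w_k$ and the $w_kw_{k'}$, $k<k'$, are linearly independent over $\R(t,x)$.

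The $w_kw_{k'}$ part of Burgers' equation gives $d_kd_{k'}=0$. Suppose $d_k\neq0$ and let $m_k=(\ell+\ell^*)/2$. We compare with the equation for $m_k+w_k$. The $w_k$ part gives $\partial_x((m-m_k)w_k)=0$, so $m=m_k$, and then the rational part gives $d_k^2=1$. Thus $\xi^{(l)}$ is one of the two branches. If all $d_k$ vanish, $\xi^{(l)}$ is an affine solution whose slope is asymptotic to $1/t$, hence the velocity of a line.

Let $\sigma_B$ be the sum of $\nu$ over the beam $B=(g,l)$. For $l'\neq l$, the only term of $\xi^{(l')}$ with a pole at $t_{g,l,l'}$ is $\sigma_Bx_{l'}/(t-t_{g,l,l'})$. So if $\sigma_B\neq0$, then $\sigma_B=1$ and $\xi^{(l')}$ is equal to this term for every $l'\neq l$. Since $d\geq3$, this happens for at most one beam. By parity, $\sigma_B=1$ exactly when $B$ contains a hyperbola with $d_k\neq0$. We are left with two cases. In the first one $\sum\nu_j\xi_j=\xi_{j_0}$ for a pump $j_0$, and we set $\nu'=\nu-e_{j_0}$. In the second one every $\xi^{(l)}$ comes from a line, and we set $\nu'=\nu$.

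In both cases $\nu'$ takes the same value on the two branches of each hyperbola and has sum zero on each beam. Moreover $\sum\nu'_j|\xi_j|^2$ is zero or a sum of squares $\ell_{T,z}^2$, so it has no residue at $t=-T_g^*$. By \eqref{trace} this means that $\sum\nu'_k\kappa_k/(T_k-T_g^*)=0$, where the sum is over the hyperbolas of $g$. By the choice of the $\gamma_{lk}$, the values of $\nu'$ on the four hyperbolas of each beam of $g$ are $(-2k',k',2k'',-k'')$, with integers $k',k''$ independent of $l$. The sum over a beam gives $k'=k''=:k_g$.

Therefore $\nu''=\nu'-\sum k_g\rho^g$ is supported on signal waves. By \eqref{relation}, $\sum\nu''_j\xi_{j,1}$ is zero in the first case and of the form $\ell_{T,z}$ in the second. On each class $\sigma$ for which $-T_\sigma$ is not a pole of this function we get $\sum\nu''_j\sqrt{\mathsf p_j}=0$, so $\nu''=0$ there. This settles the first case. In the second case one class remains, and on it $(\sum\nu''_j\sqrt{\mathsf p_j})^2=\sum\nu''_j\mathsf p_j$. Hence $\nu''_j\nu''_{j'}=0$ for $j\neq j'$, and $\nu''=e_j$.
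\end{proof}

Let $\J_n$ be the set of all waves of the steps $k\geq n_0$ with $|k-n|\leq n^{9/10}$.

\begin{lem}\label{sublevel}
Fix $K_0$ and use the units of step $n$. Let $\nu$ be supported on at most $K_0$ waves of $\J_n$, with $|\nu|\leq H^{K_0}$ and $D_\nu\not\equiv0$. Then, with constants depending also on $K_0$,
$$\big|\{(t,x)\in[0,H]\times[-H,H]^d:\ |D_\nu|\leq\epsilon\}\big|\leq H^C\epsilon^c,\qquad0<\epsilon<1.$$
\end{lem}
\begin{proof}
After multiplication by a common positive integer smaller than $H$, the parameters $T,T^*,z,\kappa$ of these waves are algebraic integers of a fixed number field, with conjugates smaller than $H$. We multiply $D_\nu$ by an integer and by the squares of the denominators $t+T$, $t+T^*$. This gives a nonzero function which is integral over $\Z[t,x]$ and lies in an extension of $\Q(t,x)$ of bounded degree. Its norm $P$ is a nonzero element of $\Z[t,x]$ of bounded degree, so $\sup|P|\geq c$ on the box. All the conjugates are bounded by $H^C$ there, hence $|P|\leq H^C|D_\nu|$. We conclude by the Remez inequality \cite{BG}: if $\deg P\leq m$ and $B\subset\R^{d+1}$ is a box, then $|\{|P|\leq\epsilon\sup_B|P|\}\cap B|\leq C\epsilon^{1/m}|B|$.
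\end{proof}

\section{The transport system}
We attach to each wave an amplitude $A_j(t,\xi)$, $t\geq t_{n_0}$, and set $a_j(t,x)=(J_j^{-1/2}A_j)(t,\xi_j(t,x))$. Let $\rho(t)=\rho^g$ for $t\in I_g$, and $\rho(t)=0$ outside the windows. For $t\in[t_n,t_{n+1}]$ we write $F_j=F_j^{\rho(t)}((a_k)_{k\in\J_n})$ and we require
\begin{equation}\label{system}
i\partial_tA_j=J_j^{1/2}F_j\big|_{x=X_j(\xi)+t\xi}\quad(j\in\J_n),\qquad\partial_tA_j=0\quad(j\notin\J_n).
\end{equation}
The first equation is $i(\partial_t+\xi_j\cdot\nabla+\frac12\mathrm{div}\,\xi_j)a_j=F_j$.

Let $\Xi_j=(L_n/T_n)[0.8,2.2]^d$ for the class $n$ and $\Xi_j=(L_n/2T_n)[0.8,2.2]^d$ for the class $n+\frac12$. For a pump of the gate $g$, let $\Xi_j$ be the set of the $\xi$ whose ray meets $I_g\times\{|x|_\infty\leq21L\}$. We define
$$\beta_k(t)=\sum_{j\text{ of step }k}\Big(\|A_j\|_{L^\infty_{t,\xi}}\sup_{\Xi_j}J_j(t,\cdot)^{-1/2}\Big)^\alpha.$$

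\begin{prop}\label{transport}
The system \eqref{system} has a solution with the following properties.
\begin{enumerate}
\item For $j$ of step $k$, $A_j(t)$ is supported in $\Xi_j$, at distance at least $cL_k/T_k$ from the boundary. At any point $(t,x)$ with $t\in[t_n,t_{n+1}]$, at most $C$ of the $a_j$, $j\in\J_n$, are nonzero. If the two pumps $(1,1,\pm)$ of $g$ are both nonzero at $(t,x)$, then $t\in I_g$.
\item We have $\int_0^\infty\beta_k\,dt\leq Ck^{5/6}$, and $\beta_k(t)\leq e^{Ck}T_k^{-1}(1+t/T_k)^{-d\alpha/2}$ for $t\notin(t_k,t_{k+1})$.
\item In the units of step $n$, for $t\in[t_n,t_{n+1}]$ and $j\in\J_n$,
$$\|A_j(t)\|_{C^{\alpha/4}_\xi}+\dd(t)^{3/4}\|\partial_tA_j(t)\|_{C^{\alpha/4}_\xi}\leq H_0^C.$$
Here $\dd(t)$ is the minimum of $1$ and the distance to the focal times.
\item The pumps and the sink of step $k$ satisfy $\langle N_j\rangle\|A_j(t)\|_{L^2}\leq e^{-ck}$ for all $t$, and its other waves satisfy $\|A_j(t)\|_{L^2}^2\leq Cm_k$. At time $t_n$ we have $\|A_{(n,j)}\|_{L^2}^2=m_n(\mu_j+o(1))$ for $0\leq j\leq K$, while every other wave, of any step $k$, satisfies $\langle N_j\rangle\|A_j(t_n)\|_{L^2}\leq C\delta_k^{1/4}$.
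\end{enumerate}
\end{prop}
\begin{proof}
The proof has five steps.

\medskip
\noindent\emph{Step One: the geometry of the rays.}

The resonant interactions will take place in the consecutive regions
\begin{align*}
\Omega_n&=\{t_n\leq t\leq s_n/8,\ |x|_\infty\leq3L_n(1+t/T_n)\},\\
\Omega_n'&=\{s_n/8\leq t\leq t_{n+1},\ |x|_\infty\leq20L_{n+1}\}.
\end{align*}
By \eqref{scales}, the regions before $\Omega_n'$ lie in $|x|_\infty<0.39L_{n+1}$, and those after it lie in $|x|_\infty<0.39\,tL_n/T_n$. Consider the rays with $\xi\in\Xi_j$. Those of class $n$ stay in $\Omega'_{n-1}$, $\Omega_n$, $\Omega_n'$ at the corresponding times and meet no other region. Those of class $n+\frac12$ do the same with $\Omega_n'$.

For a pump of step $n$ in the beam $(g,l)$ we have on $\Xi_j$
\begin{equation}\label{pumpgeom}
\pm\xi_l\sim R_nL/s,\qquad|\xi_{l'}|\leq CL/(\delta s)\quad(l'\neq l),\qquad X'_{j,l}\sim s.
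\end{equation}
Indeed on $I_g\times\{|x|_\infty\leq21L\}$ we have $|\ell|+|\ell^*|\leq CL/s$, $w\sim R_nL/s$, and
$$\frac1{t+X'_{j,l}}=\partial_x\xi_\pm=\frac1{2(t+T)}+\frac1{2(t+T_g^*)}+O\Big(\frac1{R_ns}\Big).$$
Since $L/s=L_n/T_n$, such a ray meets only the region containing its window, and spends there a time $O(s/R_n)$.

It also follows that for $t\notin(t_k,t_{k+1})$ the rays of step $k$ satisfy $|x|=e^{O(k)}L_k(1+t/T_k)$. For $t\in[t_n,t_{n+1}]$ this reads $|x|=e^{O(k)}L_k$ if $k>n$, and $|x|/t=e^{O(k)}L_k/T_k$ if $k<n$. The sequences $L_k$ and $T_k/L_k$ increase by a factor at least $e^{ck}$ at each step. Hence only boundedly many waves of $\J_n$ reach a given point.

\medskip
\noindent\emph{Step Two: the solution in one region.}

In $\Omega_n$ we use the variables
$$q=\frac x{L_n(1+t/T_n)},\quad a_j=\varkappa b_j,\quad d\tau=\varkappa^\alpha dt,\quad\varkappa=m_n^{1/2}\big(L_n(1+t/T_n)\big)^{-d/2}.$$
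In $\Omega_n'$ we use $q=x/L_{n+1}$, $a_j=s_n^{-1/\alpha}b_j$ and $\tau=t/s_n$. The region becomes the product of an interval of bounded length and a fixed cube, and the system becomes
\begin{equation}\label{local}
i(\partial_\tau+V_j\cdot\nabla_q+\tfrac12\mathrm{div}\,V_j)b_j=F_j(b).
\end{equation}
For a signal wave $V_j-V_j^0$ is independent of $q$ and $\int|V_j-V_j^0|d\tau\leq C\eta_n$. Here $V_j^0=0$ in $\Omega_n$, and $V_j^0=q/(\tau+T_\sigma/s_n)$ for the class $\sigma$ in $\Omega_n'$.

We prescribe the signal waves at the initial time. A pump of the beam $(g,l)$ is prescribed on its inflow face, which is orthogonal to the direction $l$, as $p_j(\tau)\psi$. Its inflow through the other faces is zero. The smooth cut-off $\psi$ equals $1$ if $\max_{l'\neq l}|x_{l'}|\leq5L$ and vanishes if this maximum exceeds $5.5L$. The functions $p_j$ will be supported in $I_g$, at distance $c\delta$ from its ends, with
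$$|p_j|\leq C\delta^{-1/\alpha},\qquad|p_j'|\leq n^C,\qquad\int|p_j|^\alpha d\tau\leq C.$$

By Lemma~\ref{avg}(3), supports follow the rays outside the windows. By Lemma~\ref{avg}(4), inside the windows the union of the signal supports spreads at most with the signal speeds. Hence the signal supports in $\xi$ grow by $O(\delta_nL_k/T_k)$, where $k$ is the step of the wave. Since $\sum_{n\geq n_0}\delta_n=o(1)$, the data chosen below will stay in the rescaled cubes $[0.9,2.1]^d$. In particular, during a window the signal only meets pump rays on which $\psi=1$.

We call \emph{model} a family $\tilde b$ of signal amplitudes with the same initial data and the same support properties, such that for some $M\leq C$:
\begin{itemize}
\item $|\tilde b|\leq M$ and $\mathrm{Lip}_q\,\tilde b\leq M\exp(2n^{4/3})$;
\item up to an error $O(e^{-cn}M)$, $\tilde b$ solves \eqref{local} with $V_j^0$ in place of $V_j$ and $p(\tau)$ in place of the pumps.
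\end{itemize}
We claim that, if there is a model, then \eqref{local} has a solution in the whole region. Its pumps are $p_j(\tau)\psi+O(n^C/R_n)$, and
\begin{equation}\label{close}
|b_j-\tilde b_j|\leq Ce^{-cn}M\ \ (j\ \hbox{signal}),\qquad\mathrm{Lip}_q\,b\leq C\,\mathrm{Lip}_q(\hbox{initial data})+n^C.
\end{equation}
Local solutions are obtained by integration along the characteristics, so it suffices to prove a priori bounds. Assume that the signal is bounded by $2M$ and the pumps by $|p(\tau)|+1$. A pump crosses the cube in time $O(1/R_n)$, and $|F_j|+|\nabla V_j|\leq n^C$ on its way. This gives the statement on the pumps. For a signal index, Lemma~\ref{avg}(1) and (4) then give
$$|F_j(b)-F_j(\tilde b,p)|\leq C(1+|p|^\alpha)\sum_{k\ \rm signal}|b_k-\tilde b_k|+C(n^C/R_n)^\alpha M.$$
Since $\eta_n\exp(2n^{4/3})\leq e^{-n}$, Gronwall's lemma gives the first bound in \eqref{close} and closes the bootstrap. For the second one we take difference quotients. Let $\Lambda_s,\Lambda_p$ be the largest Lipschitz constants of the signal and of the pumps up to time $\tau$. Then
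$$\Lambda_p\leq n^C+\frac{n^C}{R_n}(\Lambda_s+\Lambda_p),\qquad\Lambda_s\leq\mathrm{Lip}_q(\hbox{initial data})+C\int^\tau(1+|p|^\alpha)(\Lambda_s+\Lambda_p),$$
and Gronwall's lemma applies again.

\medskip
\noindent\emph{Step Three: induction on $n$.}

Write $A_{(n,j)}(t,\xi)=m_n^{1/2}(T_n/L_n)^{d/2}B_{n,j}(t,T_n\xi/L_n)$. In $\Omega_n$ the profiles $B_{n,j}$ and $b_{(n,j)}$ differ by a translation of size $O(\eta_n)$. Let $Q=[1,2]^d$ and $\chi_n(q)=\min(1,\mathrm{dist}(q,Q^c)/\delta_n)$. We prove that at time $t_n$, for $0\leq j\leq K+1$,
\begin{equation}\label{induction}
|B_{n,j}|\leq C_0,\qquad\|B_{n,j}-\mathsf b_j1_Q\|_{L^2}\leq C_0\delta_n^{1/2},\qquad\mathrm{Lip}\,B_{n,j}\leq\exp(n^{4/3}),
\end{equation}
with constants $\mathsf b_j$ such that $|\mathsf b_j|^2=\mu_j$. For $n=n_0$ we take $B_{n,j}=\sqrt{\mu_j}\chi_n$. Assume \eqref{induction} for some $n$.

In $\Omega_n$ the window has $\tau$-length at least $\tau_0$, by \eqref{Tn}. We let $\mathsf b$ evolve by $i\dot b_j=F_j^0(b)$ until the window opens, and take the corresponding $p$ from Lemma~\ref{control}. As a model we solve $i\partial_\tau\tilde b_j=F_j(\tilde b,p)$ for each $q$. This flow preserves $\sum|\tilde b_j|^2$ by Lemma~\ref{avg}(2), and it is Lipschitz on bounded sets. So at time $s_n/8$ the bounds \eqref{induction} still hold up to a constant factor, now with $|\mathsf b_j|^2=\lambda^{-2}\mu_{j-1}$ for $0\leq j\leq K$.

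In $\Omega_n'$ the signal has size $\epsilon_n=s_n^{1/\alpha}m_{n+1}^{1/2}L_{n+1}^{-d/2}$, and $e^{-Cn}\leq\epsilon_n\leq e^{-cn}$ by \eqref{Tn} and \eqref{scales}. The new sink starts with $B_{n+1,K+1}=\chi_n$, the seeds are chosen below, and the other new signal waves start from zero. In each linear gate we take $p=\zeta(\tau)p^0$, with a smooth bump $\zeta\geq0$. As a model we take the linear system obtained by dropping the remainder in Lemma~\ref{linear}. This system is unitary in $L^2$, and bounded in $L^\infty$ and in the Lipschitz norm.

If its two waves have the same velocity, a gate multiplies all amplitudes by a common constant phase and acts on the pair by
$$(b,b')\mapsto(b\cos\theta-ib'\sin\theta,\ b'\cos\theta-ib\sin\theta),\qquad\theta=\mathsf c_1\int\zeta^\alpha d\tau.$$
All the windows lie in $[1,1+k_*\delta_n]$ and the $V_j^0$ are bounded in $C^1$. So for constant multiples of $1_Q$ the same formula holds for every gate, up to a relative error $O(\delta_n^{1/2})$ in $L^2$. For each $j=1,\dots,K$ we choose $|\theta|=\pi/2$, $\delta_n^{1/4}$, $\pi/2$ in the three successive gates.

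At $\tau=1$, the wave $(n,j)$ divided by $\epsilon_n$ is $O(\delta_n^{1/2})$-close in $L^2$ to $1_Q$ times a constant of modulus $\sqrt{\mu_{j-1}}$. The first gate moves it to $(n+\frac12,j)$. When the second gate opens, this wave equals $\epsilon_n\mathcal B$, where
$$\|\mathcal B-\mathsf b1_Q\|_{L^2}\leq C\delta_n^{1/2},\qquad|\mathsf b|^2=\mu_{j-1}.$$
In the model $\mathcal B$ does not depend on the seeds. We choose the initial value of the seed $(n+\frac12,K+j)$ so that at this moment it equals $\epsilon_n\mathcal B'$, where
$$\mathcal B\cos\theta-i\mathcal B'\sin\theta=\mathsf b\chi_n.$$
Then $\|\mathcal B'\|_{L^2}\leq C(|\theta|+\delta_n^{1/2}/|\theta|)\leq C\delta_n^{1/4}$ and $|\mathcal B'|\leq C\delta_n^{-1/4}$. The two waves have the same velocity $V^0$. Hence the second gate produces exactly the transported profile $\epsilon_n\mathsf b\chi_n$, up to a constant phase. The third gate moves it to $(n+1,j-1)$.

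We may take $M=C\epsilon_n\delta_n^{-1/4}$, so the neglected remainder $O(M^{1+\alpha})$ is admissible and \eqref{close} applies. In the model, the class $n+1$ satisfies the first two bounds of \eqref{induction} with a constant independent of $C_0$, because it is produced from $\chi_n$ alone. We fix $C_0$ to be twice that constant; the error in \eqref{close} is then absorbed for $n_0$ large. The Lipschitz constant is at most $Cn\exp(n^{4/3})+e^{Cn}\leq\exp((n+1)^{4/3})$. This proves \eqref{induction} for $n+1$.

We also record that the waves $(n,j)$, $j\leq K$, leave $\Omega_n'$ with $\|A\|_{L^2}\leq Cm_n^{1/2}\delta_n^{1/4}$. The class $n+\frac12$ satisfies this bound both when it enters and when it leaves.

\medskip
\noindent\emph{Step Four: extension outside the regions, and proof of (1) and (3).}

During a window the signal waves of the gate vanish outside the region, and two of them have entries $\pm1$ in $\rho^g$. By Lemma~\ref{avg}(3), outside the regions \eqref{system} reduces to $i\partial_tA_j=G_jA_j$ for $j\in\J_n$. Each ray spends an interval of time in the regions. We first extend $|A_j|$ as a constant before and after this interval. This determines all the $G_j$. We then obtain the phase of $A_j$ by integrating $G_j$ along the ray, over the times when $j\in\J_n$. A wave which was not considered in a region has $a_j=F_j=0$ there. So we have solved \eqref{system}.

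Only the last assertion of (1) remains to be checked. By Lemma~\ref{avg}(4), a pump of even weight lives on the rays with nonzero inflow. For the pumps $(1,1,\pm)$ these rays cross $x_1=0$ at times in $I_g$, in opposite directions. Two such rays can meet only at an intermediate time.

We pass to the units of step $n$. The scales of the steps in $\J_n$ lie between $H_0^{-C}$ and $H_0^C$. By \eqref{close} and \eqref{induction}, the amplitudes are $H_0^C$-Lipschitz in $\xi$ inside the regions. The entry and exit times are Lipschitz too, as the pumps cross their faces transversally. Hence $|A_j|$ is $H_0^C$-Lipschitz at all times. The focal times of a pump are separated, so $|a_j|\leq H_0^C\dd^{-1/2}$ and $\mathrm{Lip}_x|a_j|\leq H_0^C\dd^{-3/2}$. By interpolation and Lemma~\ref{avg}(3),
$$\|G_j(t)\|_{C_x^{\alpha/4}}\leq H_0^C\dd(t)^{-3/4},$$
which is integrable in time. We integrate this bound over the steps between $n$ and the step of $j$, and obtain the estimate of $A_j$ in (3). The estimate of $\partial_tA_j$ follows from $i\partial_tA_j=G_jA_j$ outside the windows, and from \eqref{system} inside them, where $\dd\geq c$.

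\medskip
\noindent\emph{Step Five: proof of (2) and (4).}

The signal waves of step $k$ contribute $O(1)$ to $\int\beta_k$, by \eqref{Tn} and $d\alpha/2>1$. For a pump, \eqref{pumpgeom} gives $\|A_j\|_{L^\infty}^2\leq C(\delta s)^{-2/\alpha}s(\delta s)^{d-1}$. With time measured in multiples of $s$, its contribution is at most
$$\frac C\delta\int_0^\infty(1+t)^{-\alpha/2}\prod_{l'\neq l}\Big(\frac\delta{|t-t_{g,l,l'}|}\Big)^{\alpha/2}dt\leq C\delta^{-1/d}\leq Ck^{5/6}.$$
Here the part $|t-1|\leq C\delta$ is $O(1)$, because the focal times are $\delta$-separated and $\alpha<2$. On the rest we used $(d-1)\alpha/2>1-1/d$ and $d\alpha/2>1$. The pointwise bound in (2) follows from the same expressions.

By \eqref{pumpgeom} a pump also satisfies
$$\|A_j\|_{L^2}^2\leq CR_k(\delta s)^{-2/\alpha}L^d\leq k^CR_k^{d+1}m_k.$$
By \eqref{pumpN}, $\langle N_j\rangle^2\|A_j\|_{L^2}^2\leq k^C2^{k/3}|\lambda|^{-k}\leq e^{-ck}$. The statements of (4) on signal waves were proved in Step Three.
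\end{proof}

\section{Geometric optics and proof of Proposition \ref{key}}
For each wave we introduce two isometries from $L^2_\xi$ into $L^2_{x,y}$:
\begin{align*}
\U_j(t)A&=(4\pi)^{-d/2}e^{i(N_jy-N_j^2t)}\int e^{\frac i2(x\cdot\xi-\frac t2|\xi|^2-S_j(\xi))}A(\xi)\,d\xi,\\
\W_j(t)A&=e^{i\Phi_j}(J_j^{-1/2}A)(\xi_j(t,x)).
\end{align*}
Notice that $\U_j(t)=e^{it\Delta}\U_j(0)$. For $j$ of step $k$, a tilde will now denote convolution in $\xi$ with a standard mollifier at scale $\exp(-k^{39/20})L_k/T_k$. We set
$$v^0(t)=\sum_j\U_j(t)\tilde A_j(t),\qquad\hbox{so that}\qquad(i\partial_t+\Delta)v^0=\sum_j\U_j(t)\,i\partial_t\tilde A_j(t).$$
The function $v$ will be $v^0$ plus a small corrector.

\medskip
\noindent\emph{Step One: stationary phase.}

Let $j$ be a wave of step $n$, and use the units of this step. The phase in $\U_j$ is a sum of functions of one variable, with second derivatives $-(t+X'_{j,l})/2h_n$. Van der Corput's lemma in each variable \cite[Chapter VIII]{St} gives
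\begin{equation}\label{vdc}
\|\U_j(t)\tilde A_j(t)\|_{L^\infty}\leq H^C\dd(t)^{-1/2},\qquad t\in[t_n,t_{n+1}].
\end{equation}
Let $Z_n$ be the $H^{-C_1}$-neighbourhood of the focal times of step $n$. We fix $C_1$ so large that $\int_{Z_n}H^C\dd^{-3/4}dt\leq H^{-1}$, where $C$ is large compared with the constant in \eqref{vdc}.

For $t\geq0$ outside $Z_n$ we have $H^{-C}\leq|t+X'_{j,l}|/(1+t)\leq H^C$ on $\R$. Any fixed number of higher derivatives of $X_j$ is bounded by $H^C$. Let $A$ be bounded and supported as in Proposition~\ref{transport}(1). The stationary phase formula at the unique critical point has a remainder $H^Ch_n(1+t)^{-d/2}\|A\|_{L^\infty}$, uniformly in $x$. Hence
\begin{equation}\label{sp}
\|(\U_j-\W_j)\tilde A\|_{L^\infty}\leq h_n^{1/2}\|A\|_{L^\infty}\inf_{\Xi_j}J_j^{-1/2}.
\end{equation}
Since both operators are isometries, we also have
\begin{equation}\label{sp2}
\|(\U_j-\W_j)\tilde A\|_{L^2}^2\leq2\|\W_j\tilde A\|_{L^1}\|(\U_j-\W_j)\tilde A\|_{L^\infty}.
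\end{equation}
By \eqref{sp} and $\alpha\leq1$, step $k$ contributes at most $2\beta_k(t)$ to $\|v^0(t)\|_{L^\infty}^\alpha$ when $t\notin Z_k$. Proposition~\ref{transport}(2) and $T_{k+1}/T_k\geq e^{ck}$ give
\begin{equation}\label{far}
\sum_{k>n+n^{9/10}}\int_0^{t_{n+1}}\beta_k\,dt+\sum_{k<n-n^{9/10}}\int_{t_n}^\infty\beta_k\,dt\leq H_0^{-c}.
\end{equation}
Together with \eqref{vdc} and $\sum_{k\leq2n}k^{5/6}\leq Cn^{11/6}$, this proves \eqref{action} for $v^0$.

\medskip
\noindent\emph{Step Two: reduction to the oscillating terms.}

We work on $[t_n,t_{n+1}]$ in the units of step $n$. We call negligible a term of size $H_0^{-c}$ in $L^1_tL^2_{x,y}$. Write $v^0=v'+v''$, where $v'$ is the sum over $\J_n$. Since $\alpha\leq1$,
$$|F(v^0)-F(v')|\leq C\|v''\|_{L^\infty}^\alpha(|v'|+|v''|).$$
This is negligible by \eqref{far}, because the $L^2$ norms are at most $e^{Cn}$. On $Z_n$, both $F(v')$ and $(i\partial_t+\Delta)v^0$ are negligible by \eqref{vdc}, Proposition~\ref{transport}(3) and the choice of $C_1$.

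Outside $Z_n$ we replace $\U_j$ by $\W_j$, using \eqref{sp} and \eqref{sp2}. We then remove the tildes. By Proposition~\ref{transport}(3), the $L^2$ error is $H^{-c}$ for $A_j$ and $H^{-c}\dd^{-3/4}$ for $\partial_tA_j$. In view of \eqref{system} and of the bound on $\int\beta_k$, up to negligible terms
$$F(v^0)-(i\partial_t+\Delta)v^0=1_{t\notin Z_n}\,\mathcal N,\qquad\mathcal N=F\Big(\sum_{j\in\J_n}a_je^{i\Phi_j}\Big)-\sum_{j\in\J_n}F_je^{i\Phi_j}.$$

Outside $Z_n$ the $a_j$ are supported in $|x|_\infty\leq H$ and bounded by $H^C$ in $C^{\alpha/4}_{t,x}$. We divide this set into $H^{O(1)}$ boxes of diameter at most $H^{-C_2}$, on each of which $\rho(t)$ is constant. On a box we freeze the $a_j$ at the centre, where at most $C$ of them are nonzero. We then replace the Lipschitz function $\omega\mapsto F(\sum a_je^{i\omega_j})$ by its Fej\'er mean of degree $\lceil H^{C_2}\rceil$, in both terms of $\mathcal N$. For $C_2$ large the total error is negligible.

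The frequencies $\nu$ of this trigonometric polynomial satisfy $\sum\nu_j=1$, and are supported on the waves which are nonzero at the centre. Suppose that $D_\nu\equiv0$, and write $\nu=e_j+\sum k_g\rho^g$ by Lemma~\ref{closed}. If $k_g\neq0$, then $\nu$ does not vanish at the pumps $(1,1,\pm)$ of $g$, since their weight is $-2$. By Proposition~\ref{transport}(1) the centre has $t\in I_g$. Hence $\nu\in e_j+\Z\rho(t)$, for a unique $j\in\J_n$. For all such $\nu$ we have $\nu\cdot\Phi=\Phi_j$, and these terms cancel exactly the second sum in $\mathcal N$.

So, up to a negligible error, $\mathcal N$ is a sum of at most $H^C$ terms
\begin{equation}\label{terms}
\mathsf f\,1_{\mathsf Q}\,e^{i\nu\cdot\Phi},\qquad\mathsf f\in\C,\quad|\mathsf f|+|\nu|\leq H^C,\quad D_\nu\not\equiv0,
\end{equation}
where $\mathsf Q$ is a box and $\nu$ has at most $C$ nonzero entries.

\medskip
\noindent\emph{Step Three: the corrector.}

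For a smooth function $G(t,x)$ supported in $\mathsf Q$ we have
$$(i\partial_t+h_n\Delta_x+T_n\partial_y^2)(Ge^{i\nu\cdot\Phi})=\Big(-\frac{D'_\nu}{4h_n}G+O(H^C\|G\|_{C^2})\Big)e^{i\nu\cdot\Phi},$$
where
$$D'_\nu=D_\nu+4(T_n/L_n)^2\Big(\big(\sum\nu_jN_j\big)^2-\sum\nu_jN_j^2\Big).$$
If the last bracket is a nonzero integer, then $|D'_\nu|\geq1$ on $\mathsf Q$ by \eqref{scales}. Otherwise Lemma~\ref{sublevel} applies to $D'_\nu$. In both cases, given $C_3$, there are $C_4$ and a smooth cut-off $0\leq\varphi\leq1$ such that:
\begin{itemize}
\item $\varphi$ is supported in the interior of $\mathsf Q\cap\{|D'_\nu|\geq H^{-C_4}\}$;
\item $\varphi=1$ on $\mathsf Q$ outside a set of measure $H^{-C_3}$;
\item $\|\varphi/D'_\nu\|_{C^2}$ is bounded by a fixed power of $H$.
\end{itemize}
We take $G=-4h_n\mathsf f\varphi/D'_\nu$, and we let $v-v^0$ be the sum of the $Ge^{i\nu\cdot\Phi}$ over the terms \eqref{terms}. This corrector is smooth, vanishes at $t_n$ and $t_{n+1}$, and is $O(h_nH^C)$ in $L^2\cap L^\infty$. For $C_3$ large it cancels the terms \eqref{terms} up to a negligible error, and $F(v)-F(v^0)$ is negligible too. This proves \eqref{action} and \eqref{error}.

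\medskip
\noindent\emph{Step Four: the norms.}

We return to the original variables. Since $|\xi|\leq1$ on every $\Xi_j$, we have $\|\U_j\tilde A_j\|_{H^1}^2=(N_j^2+O(1))\|\tilde A_j\|_{L^2}^2$. We apply Proposition~\ref{transport}(4) at time $t_n$. The waves $(n,j)$, $j\leq K$, have distinct $y$-frequencies. By Proposition~\ref{transport}(3) the mollification changes their masses by $o(m_n)$, so their sum has squared $H^1$ norm
$$\sum_{j<K}\lambda^{2(n+j)}m_n\mu_j+o(1)=E^2+o(1).$$
The pumps and the sinks have total $H^1$ norm $o(1)$. Among the remaining waves, boundedly many share a given $y$-frequency. By orthogonality their sum has squared $H^1$ norm at most $C\sum_{k\geq n_0}k^{-5/4}=o(1)$. This gives \eqref{norms}, and in the same way $v^0$ is bounded in $H^1$.

Finally $e^{-it\Delta}v^0(t)=\sum\U_j(0)\tilde A_j(t)$. Each term is eventually constant, and the series converges in $L^2$ uniformly in $t$. So it has a limit in $L^2$. This limit contains only the final values of the amplitudes, hence its $H^1$ norm is $o(1)$ by the bounds above. \hfill$\Box$

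\section{Proof of Theorem \ref{main}}
Let $v$ be given by Proposition~\ref{key}, and let $u_k$ be the global solution from \cite{TV} with $u_k(t_k)=v(t_k)$. By Lemma~\ref{mono},
$$\Big|\frac d{dt}\|u_k-v\|_{L^2}\Big|\leq\|v\|_{L^\infty}^\alpha\|u_k-v\|_{L^2}+\|i\partial_tv+\Delta v-F(v)\|_{L^2}.$$
We integrate backwards from $t_k$. Since $11/6<19/10$, \eqref{action} and \eqref{error} give, for $t_n\leq t\leq t_k$,
\begin{equation}\label{shadow}
\|u_k(t)-v(t)\|_{L^2}\leq\sum_{l\geq n}\exp(Cl^{11/6}-cl^{19/10})\leq\exp(-\tfrac c2n^{19/10}).
\end{equation}
The mass of $u_k$ is $o(1)$. By the Gagliardo--Nirenberg inequality, so is its potential energy at time $t_k$. Hence \eqref{norms} and the conservation laws give $\sup_t\|u_k(t)\|_{H^1}\leq E+o(1)$.

By the equation, a subsequence of $u_k$ converges weakly in $H^1$ at every time, and strongly in $L^2_{loc}$. The limit $u\in L^\infty_tH^1_{x,y}$ solves the equation, and satisfies the same $H^1$ bound and \eqref{shadow} for all $t\geq t_n$.

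Let us check that $u$ is the solution given by \cite{TV} with datum $u(t_{n_0})$. The pair $r=4/(2-\alpha)$, $q=8/(d\alpha)>2$ satisfies $2/q+d/r=d/2$. So the Duhamel operator maps $L^{q'}_tL^{r'}_xL^2_y$ to $L^q_tL^r_xL^2_y$ (see \cite[Section 2]{TV}). Moreover $H^1_{x,y}\subset L^r_xL^2_y\cap L^2_xL^\infty_y$. Two solutions $u,u'\in L^\infty_tH^1_{x,y}$ with the same datum therefore satisfy, on an interval of length $T$,
$$\|u-u'\|_{L^q_tL^r_xL^2_y}\leq CT^{1-2/q}\big(\|u\|_{L^\infty_tH^1}+\|u'\|_{L^\infty_tH^1}\big)^\alpha\|u-u'\|_{L^q_tL^r_xL^2_y},$$
and they coincide.

By \eqref{shadow}, $e^{-it\Delta}u(t)$ has the same $L^2$ limit as $e^{-it\Delta}v(t)$, and this limit has $H^1$ norm $o(1)$. By interpolation the convergence holds in $H^s$ for every $s<1$. On the other hand, \eqref{norms} and \eqref{shadow} give
$$\|u(t_{n_0})\|_{H^1}\geq\|\Pi\partial_yv(t_{n_0})\|_{L^2}-2^{n_0}\|u(t_{n_0})-v(t_{n_0})\|_{L^2}=E+o(1).$$
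The potential energy of $u$ is $o(1)$ at all times, so the conservation laws yield $\|u(t)\|_{H^1}=E+o(1)$ for every $t\geq t_{n_0}$. It remains to take $n_0$ large, depending on $\varepsilon$, and to move the origin of time to $t_{n_0}$. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{Ba} J. E. Barab, \emph{Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation}, J. Math. Phys. 25 (1984), 3270--3273.
\bibitem{BG} Yu. Brudnyi, M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.
\bibitem{BGTV} N. Burq, V. Georgiev, N. Tzvetkov, N. Visciglia, \emph{$H^1$ scattering for mass-subcritical NLS with short-range nonlinearity and initial data in $\Sigma$}, Ann. Henri Poincar\'e 24 (2023), 1355--1376.
\bibitem{CDS} R. Carles, E. Dumas, C. Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. 42 (2010), 489--518.
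\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CH} T. Cazenave, A. Haraux, \emph{\'Equations d'\'evolution avec non lin\'earit\'e logarithmique}, Ann. Fac. Sci. Toulouse Math. 2 (1980), 21--51.
\bibitem{Ch} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem{CGYZ} X. Cheng, Z. Guo, K. Yang, L. Zhao, \emph{On scattering for the cubic defocusing nonlinear Schr\"odinger equation on the waveguide $\R^2\times\T$}, Rev. Mat. Iberoam. 36 (2020), 985--1011.
\bibitem{CGZ} X. Cheng, Z. Guo, Z. Zhao, \emph{On scattering for the defocusing quintic nonlinear Schr\"odinger equation on the two-dimensional cylinder}, SIAM J. Math. Anal. 52 (2020), 4185--4237.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
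\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.
\bibitem{HLP} G. H. Hardy, J. E. Littlewood, G. P\'olya, \emph{Inequalities}, 2nd ed., Cambridge University Press, 1952.
\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, \emph{Coherent and focusing multidimensional nonlinear geometric optics}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 51--113.
\bibitem{Luo} Y. Luo, \emph{Critical scattering for the nonlinear Schr\"odinger equation on waveguide manifolds}, arXiv:2506.00442.
\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.
\bibitem{SW} J. Shen, Y. Wu, \emph{Scattering for defocusing mass sub-critical NLS}, arXiv:2310.14688.
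\bibitem{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem{TY} Y. Tsutsumi, K. Yajima, \emph{The asymptotic behavior of nonlinear Schr\"odinger equations}, Bull. Amer. Math. Soc. 11 (1984), 186--188.
\bibitem{TV} N. Tzvetkov, N. Visciglia, \emph{Well-posedness and scattering for NLS on $\R^d\times\T$ in the energy space}, Rev. Mat. Iberoam. 32 (2016), 1163--1188; arXiv:1409.3938.
\bibitem{Zh} Z. Zhao, \emph{On scattering for the defocusing nonlinear Schr\"odinger equation on waveguide $\R^m\times\T$ (when $m=2,3$)}, arXiv:1712.01266.
\end{thebibliography}

\end{document}
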